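\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\vp}{\varepsilon}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Nats}{{\mathbb N}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vt}{\mathbin{\overline\otimes}}
\newcommand{\IIone}{$\text{II}_1$}

\begin{document}

\title{THE EXISTENCE OF A CARTAN MASA\\ IS NOT A LOCAL PROPERTY OF A\\ TYPE \IIone\ FACTOR}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A masa in a type \IIone\ factor is Cartan when its normalizer generates the
factor, and its Puk\'anszky invariant is then $\{1\}$. Popa characterized the
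factors having a masa with invariant $\{1\}$ by a local approximation property.
He asked for a similar characterization of the factors having a Cartan masa, and
whether these are closed under inductive limits. We settle both problems
negatively. We construct an increasing sequence of group measure space factors,
each with a unique Cartan masa and each of index 4 in the next, whose limit has
no Cartan masa.

We also prove that the separable type \IIone\ factors with a Cartan masa form a
complete analytic set. In particular this set is not Borel, so it cannot be
described by any criterion built from countably many conditions on moments of
finite subsets. The set of factors with a unique Cartan masa, up to unitary
conjugacy, is not Borel either.
\end{abstract}

\section{Introduction}\label{sec1}

A maximal abelian self-adjoint subalgebra (masa) $A$ of a type \IIone\ factor $M$
acts on $L^2(M)$ from both sides. The direct integral decomposition of this
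action gives a measure class and a multiplicity function, which make up the
measure--multiplicity invariant of \cite{NS,DSS}. The multiplicities occurring
off the diagonal form the Puk\'anszky invariant, \cite{Puk}. A basic problem is
to decide which invariants occur in a given factor. Dykema, Sinclair and Smith,
\cite{DSS}, realized every subset of $\Nats\cup\{\infty\}$ containing $\infty$ in
the free group factors and in the hyperfinite factor, and White, \cite{Wh}, then
realized every nonempty subset in the latter.

The most important case of this problem is whether $M$ has a masa whose measure
class is concentrated on a countable equivalence relation. These are exactly the
{\em Cartan} masas, those whose unitary normalizer generates $M$, \cite{FM,PS}.
By \cite{FM}, a factor has one precisely when it arises from a measured
equivalence relation and a 2-cocycle. Voiculescu, \cite{Voi}, showed that the free
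group factors have none, and absence or uniqueness of Cartan masas has since been
proved for large classes of factors, notably in \cite{OP,PV}.

Cartan masas have Puk\'anszky invariant $\{1\}$. Popa, \cite{Pmasa}, proved that
a factor has a masa with this invariant if and only if it has a local
approximation property called {\em s-thinness}, and that such factors are closed
under inductive limits. In the introduction to that paper he singled out, as
perhaps the most urgent problem in this direction, that of finding an intrinsic
local characterization of the factors with a Cartan masa. He also raised the
question of whether they are closed under inductive limits. Krogager and Vaes,
\cite{KV}, showed that s-thinness is not such a characterization, and described
the problem of finding one as wide open. In this paper we show that the class is
not closed under inductive limits, and that it has no local characterization at
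all, in the precise sense that it is not a Borel class.

In the second section we consider crossed products $B\rtimes\Gamma$ by free
groups. Their Cartan masas correspond to the Cartan masas of $B$ whose unitary
conjugacy class is fixed by $\Gamma$. This is a consequence of the dichotomy
theorem of Popa and Vaes, \cite{PV}, and arguments of the same kind appear in
\cite{Sp}.

In the third section we construct our factors. The algebra $B$ consists of the
bounded functions on a probability space with values in an infinite tensor
product of $2\times2$ matrix algebras. Two generators of $\Gamma$ rotate these
matrix algebras by independent random symmetries of a cube, and the other
generators permute them.

The fourth section contains the main technical work. We show that any Cartan masa
must, asymptotically, either contain or be orthogonal to the diagonal of each
matrix algebra, and that the random rotations can force either alternative.
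Theorems \ref{thm:exist} and \ref{thm:unique} then reduce existence and uniqueness
of Cartan masas to questions about almost invariant subsets of a countable set.
The almost invariant vectors in Lemma \ref{lem:near} are obtained as in the work
of Ozawa and Popa on weakly compact actions, \cite{OP}. Here we combine them with
a spectral gap to make the masa almost invariant under a compact group.

In the fifth section we give the counterexample for inductive limits,
Theorem \ref{thm:limit}. In the sixth we encode trees by permutations and prove
our main result, Theorem \ref{thm:main}: the factors with a Cartan masa form a
complete analytic set. Theorem \ref{thm:main2} shows that uniqueness is not a
Borel property either. The closest earlier results of this type concern
equivalence relations rather than existence, namely isomorphism of factors,
\cite{ST}, and conjugacy of Cartan masas within a fixed factor, \cite{SV,Sp}.

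All von Neumann algebras have separable preduals. Each finite one comes with a
faithful normal tracial state $\tau$, and $\E_Q$ is the trace preserving
conditional expectation onto a subalgebra $Q$. Uniqueness of a Cartan masa always
means uniqueness up to unitary conjugacy.

\section{Cartan masas in crossed products}\label{sec2}

Let $P$ and $Q$ be von Neumann subalgebras of a finite von Neumann algebra $M$.
Following Popa, we write $P\prec Q$ if there are projections $p\in P$, $q\in Q$, a
normal unital $*$--homomorphism $\phi\colon pPp\to qQq$ and a nonzero partial
isometry $v\in qMp$ such that $\phi(y)v=vy$ for $y\in pPp$. We will use the
following known results.

\begin{itemize}
\item[(R1)] Let $\cl G$ be a group of unitaries generating $P$. Then $P\prec Q$
fails if and only if there are $v_n\in\cl G$ with $\|\E_Q(yv_ny')\|_2\to0$ for all
$y,y'\in M$, \cite[Theorem 2.1, Corollary 2.3]{Prig}.
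\item[(R2)] Two Cartan masas $A_1,A_2$ of a type \IIone\ factor with $A_1\prec A_2$
are unitarily conjugate, \cite[Theorem A.1]{Pbetti}.
\item[(R3)] If $P\prec Q$ then $Q'\cap M\prec P'\cap M$, \cite[Lemma 3.5]{Va}.
\item[(R4)] If $A$ is a masa in a finite von Neumann algebra, then every
projection of that algebra is equivalent to one in $A$, \cite{Ka}.
\item[(R5)] Let $\Gamma$ be a nonabelian countable free group acting on $B$ by
trace preserving automorphisms. If $A\subseteq B\rtimes\Gamma$ is an amenable
subalgebra whose normalizer generates $B\rtimes\Gamma$, then $A\prec B$. This is
\cite[Theorem 1.6]{PV}. The other alternative there, that $B\rtimes\Gamma$ is
amenable relative to $B$, is excluded because $\Gamma$ is not amenable.
\end{itemize}

For the rest of this section, $\sigma$ is a trace preserving action of a
nonabelian countable free group $\Gamma$ on a finite von Neumann algebra $B$, and
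we suppose that the action on the center $Z$ of $B$ is free and ergodic. Let
$M=B\rtimes\Gamma$, with canonical unitaries $u_g$. Freeness gives $Z'\cap M=B$.
Thus $B'\cap M=Z$, the algebra $M$ is a type \IIone\ factor, and every masa of $B$
is a masa of $M$.

\begin{lem}\label{lem:into}
Every Cartan masa of $M$ is unitarily conjugate to one contained in $B$.
\end{lem}

\begin{proof}
Let $A$ be a Cartan masa of $M$. Call a partial isometry $v\in M$ {\em good} if
$vv^*\in A$ and $v^*Av\subseteq B$. We must find a good unitary.

By (R5) and (R3) we have $Z\prec A$. Let $p,q,\phi,v$ be as in the definition. The
projection $vv^*$ lies in $\phi(Zp)'\cap qMq$, which contains $Aq$ as a masa. By
(R4) we may multiply $v$ on the left by a partial isometry of this algebra and
arrange that $vv^*\in A$. The relation $\phi(y)v=vy$ still holds, and it shows that
$v^*Av$ commutes with $Z$. Thus there is a nonzero good partial isometry $v_0$.

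Take a maximal family of nonzero good partial isometries with orthogonal initial
projections and orthogonal final projections. Its sum $v$ is good. Suppose that
$e=1-vv^*\in A$ is nonzero, so that $f=1-v^*v\in B$ is also nonzero. Since $A$ is
Cartan and $M$ is a factor, there is a normalizing unitary $u$ with $euv_0\ne0$.
The element $v_1=euv_0u_g$ is good for every $g\in\Gamma$. By ergodicity we may
choose $g$ so that the central supports in $B$ of $f_1=v_1^*v_1$ and $f$ are not
orthogonal. Then there is a nonzero partial isometry $w\in B$ with $ww^*\le f_1$
and $w^*w\le f$. Applying (R4) to the masa $v_1^*Av_1$ of $f_1Bf_1$, we may assume
that $ww^*\in v_1^*Av_1$. Now $v_1w$ is good and can be added to the family, a
contradiction.
\end{proof}

\begin{prop}\label{prop:inv}
A masa $A$ of $B$ is Cartan in $M$ if and only if it is Cartan in $B$ and, for each
$g$ in a fixed basis of $\Gamma$, there is a unitary $w_g\in B$ such that
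$w_g\sigma_g(A)w_g^*=A$.
\end{prop}

\begin{proof}
If the conditions hold, then the unitaries $w_gu_g$ and the normalizer of $A$ in
$B$ generate $M$, so $A$ is Cartan in $M$.

Conversely, suppose that $A$ is Cartan in $M$ and fix any $g\in\Gamma$. Let $\cl V$
be the set of partial isometries $v\in B$ with $v^*v\in\sigma_g(A)$, $vv^*\in A$ and
$v\sigma_g(A)v^*=Avv^*$. If $u\in M$ is a unitary normalizing $A$, then
$b=\E_B(uu_g^*)$ satisfies
\[
(uau^*)\,b=b\,\sigma_g(a),\qquad a\in A.
\]
Hence $|b|\in\sigma_g(A)$, and the polar part of $b$ lies in $\cl V$. Since $\cl V$ is
stable under right multiplication by unitaries of $\sigma_g(A)$, the element $b$ is
in the span of $\cl V$. This span is therefore $\|\cdot\|_2$-dense in $B$.

If $w\in\cl V$ is not unitary, then $e=1-ww^*$ and $f=1-w^*w$ are nonzero and
equivalent in $B$. By density, $evf\ne0$ for some $v\in\cl V$, and $w+evf\in\cl V$
properly extends $w$. By maximality, each $v\in\cl V$ extends to a unitary
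$w\in\cl V$, and $v$ is the average of the unitaries $w$ and $w(2v^*v-1)$ of $\cl V$.
So the unitaries in $\cl V$ span a dense subspace of $B$. This gives $w_g$, and the
case $g=e$ shows that $A$ is Cartan in $B$.
\end{proof}

\section{Construction of factors}\label{sec3}

Our factors depend on the following data: a countably infinite set $I$, two
subsets $S_x,S_z\subseteq I$, and a countable, possibly empty, family
$(\theta_n)_{n\in\Lambda}$ of permutations of $I$. Let $\Gamma$ be the free group
with basis $\{g_1,g_2\}\cup\{h_n\colon n\in\Lambda\}$, and let $\Gamma_0$ be the
subgroup generated by $g_1$ and $g_2$.

In $\bb M_2$ consider the anticommuting self-adjoint unitaries
\[
x=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
and the automorphisms
\[
r_x=\Ad\big((1-\sqrt{-1}\,x)/\sqrt2\big),\qquad
r_z=\Ad\big((1-\sqrt{-1}\,z)/\sqrt2\big).
\]
These are quarter turns about two perpendicular axes, so they generate the
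rotation group of a cube, and their squares are $\Ad x$ and $\Ad z$. For $i\in I$,
let $K_i$ be the finite group generated by $\Ad x$ and $\Ad z$, together with $r_x$
if $i\in S_x$ and $r_z$ if $i\in S_z$. For $k\in K_i$ we have
\begin{equation}\label{eq:axes}
k(z)=\pm z\ \text{ if }i\notin S_x,\qquad k(x)=\pm x\ \text{ if }i\notin S_z.
\end{equation}

For $J\subseteq I$, let $R_J$ be the tracial tensor product of copies of $\bb M_2$
indexed by $J$. The compact group $K_J=\prod_{i\in J}K_i$ acts on $R_J$, and fixes
only the scalars in $L^2(R_J)$. We omit the subscript when $J=I$, and we write
$x_i,z_i\in R$ for the copies of $x,z$ in position $i$. Each $\theta_n$ defines an
automorphism of $R$, denoted by the same symbol, which sends $x_i,z_i$ to
$x_{\theta_n(i)},z_{\theta_n(i)}$.

Let $\Omega_J$ be the space of maps $\omega\colon\Gamma\to K_J$ with $\omega(e)=1$,
with the product of Haar measures, and let $\Gamma$ act on it by
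\[
(g^{-1}\omega)(\gamma)=\omega(g)^{-1}\omega(g\gamma).
\]
This is the quotient of the Bernoulli shift on $K_J^\Gamma$ by the diagonal left
action of $K_J$, the quotient map being $\xi\mapsto\xi(e)^{-1}\xi$. So the action
preserves the measure, and its restriction to $\Gamma_0$ is ergodic. The action on
$\Omega=\Omega_I$ is essentially free. Indeed, if $g\ne e$ and $\gamma\notin\{e,g^{-1}\}$,
then $\omega(g\gamma)=\omega(g)\omega(\gamma)$ holds only on a null set, because the
Haar measure of $K$ has no atoms.

Put $Z=L^\infty(\Omega)$ and $B=Z\vt R$, viewed as an algebra of $R$-valued
functions on $\Omega$. Since $\Gamma$ is free, the formulas
\begin{align}
(\sigma_{g_j}b)(\omega)&=\omega(g_j)\big(b(g_j^{-1}\omega)\big),\qquad j=1,2,\label{eq:act1}\\
(\sigma_{h_n}b)(\omega)&=\theta_n\big(b(h_n^{-1}\omega)\big),\qquad n\in\Lambda,\label{eq:act2}
\end{align}
define a trace preserving action of $\Gamma$ on $B$. The results of
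Section \ref{sec2} apply to
\[
M=B\rtimes_\sigma\Gamma ,
\]
and also to $B\rtimes\Gamma'$ for any subgroup $\Gamma'$ containing $\Gamma_0$.
We let $K$ act on $B$ pointwise, by $k(b)(\omega)=k(b(\omega))$.

The random rotations in \eqref{eq:act1} provide a spectral gap. Let $\pi$ be a
unitary representation of $K_J$ on a Hilbert space $\cl H$, and define unitaries on
$L^2(\Omega_J;\cl H)$ by
\[
(U_jf)(\omega)=\pi(\omega(g_j))f(g_j^{-1}\omega),\qquad j=1,2.
\]
Let $P$ be the projection onto the constant functions whose value is fixed by $\pi$.

\begin{lem}\label{lem:gap}
If $V_1,V_2$ are unitaries on a Hilbert space $\cl K$, then
\[
\|\eta-(1\otimes P)\eta\|^2\le2\sum_{j=1}^2\|(V_j\otimes U_j)\eta-\eta\|^2,
\qquad\eta\in\cl K\otimes L^2(\Omega_J;\cl H).
\]
\end{lem}

\begin{proof}
For $\xi\in K_J^\Gamma$ put $\hat f(\xi)=\pi(\xi(e))f(\xi(e)^{-1}\xi)$. Then
$f\mapsto\hat f$ is an isometry into $L^2(K_J^\Gamma)\otimes\cl H$ which carries $U_j$
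to the shift by $g_j$, and the integral of $\hat f$ is the value of $Pf$. On the
functions of integral zero, the shift action of $\Gamma_0$ is a multiple of the
regular representation. By Fell's absorption principle, the unitaries
$T_j=V_j\otimes U_j$ therefore define, on the kernel of $1\otimes P$, a
subrepresentation of a multiple of the regular representation of $\Gamma_0$.
Kesten's formula, \cite{Kes}, gives $\|\sum_j(T_j+T_j^*)\|\le2\sqrt3$ on this
subspace. For $\zeta=\eta-(1\otimes P)\eta$ we obtain
\[
\sum_j\|T_j\eta-\eta\|^2\ge\sum_j\|T_j\zeta-\zeta\|^2\ge(4-2\sqrt3)\|\zeta\|^2
\ge\tfrac12\|\zeta\|^2.\qedhere
\]
\end{proof}

\begin{defi}
A subset $L\subseteq I$ is {\em almost invariant} if $L\triangle\theta_n(L)$ is
finite for each $n\in\Lambda$. It is {\em admissible} if, in addition,
$S_z\backslash L$ and $S_x\cap L$ are finite.
\end{defi}

For $L\subseteq I$, let $D_L$ be the Cartan masa of $R$ generated by the $z_i$ with
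$i\in L$ and the $x_i$ with $i\notin L$. Then $A_L=Z\vt D_L$ is a Cartan masa of $B$.

\begin{prop}\label{prop:pos}
Suppose that $S_z\backslash L$ and $S_x\cap L$ are finite. Then $A_L$ is a Cartan
masa of $B\rtimes\Gamma'$, whenever $\Gamma'$ is generated by $\Gamma_0$ and some of
the $h_n$ for which $L\triangle\theta_n(L)$ is finite. In particular, $A_L$ is
Cartan in $M$ when $L$ is admissible.
\end{prop}

\begin{proof}
We verify the conditions of Proposition \ref{prop:inv}. If $L\triangle\theta_n(L)$
is finite, then $\sigma_{h_n}(A_L)=A_{\theta_n(L)}$ is conjugate to $A_L$ by a finite
product of the unitaries $(x_i+z_i)/\sqrt2$.

Let $F=(S_z\backslash L)\cup(S_x\cap L)$. By \eqref{eq:axes}, $K_{I\backslash F}$
leaves $D_L$ invariant. Since $F$ is finite, the $K_F$-component of $\omega(g_j)$ is
$\Ad v_j(\omega)$ for a unitary $v_j\in Z\otimes R_F$. Then $\Ad v_j^*\circ\sigma_{g_j}$
leaves $A_L$ invariant.
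\end{proof}

\section{Cartan masas and central sequences}\label{sec4}

We keep the notation of Section \ref{sec3}. In the next three lemmas, $A$ is an
arbitrary Cartan masa of $M$ contained in $B$, so that $Z\subseteq A$. For each $g$
in the basis of $\Gamma$ we fix a unitary $w_g$ as in Proposition \ref{prop:inv}. The
automorphism $\beta_g=\Ad w_g\circ\sigma_g$ of $B$ then commutes with $\E_A$. Limits as
$i\to\infty$ are taken along the cofinite subsets of the index set.

\begin{lem}\label{lem:near}
Given $\vp>0$, there is a finite set $F\subseteq I$ such that
\[
\|k(a)-\E_A(k(a))\|_2\le\vp
\]
for all $k\in K_{I\backslash F}$ and all unitaries $a\in A$.
\end{lem}

\begin{proof}
Let $\delta=\vp/23$ and write $w_j=w_{g_j}$, $\beta_j=\beta_{g_j}$. Choose a finite set
$F$ and unitaries $w_j'\in L^\infty(\Omega_F)\otimes R_F$ with $\|w_j-w_j'\|_2\le\delta$
for $j=1,2$. Put $J=I\backslash F$.

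Let $y\mapsto\bar y$ be the conjugate linear automorphism of $R$ given by entrywise
conjugation, let $C=Z\vt R\vt R$, and for $a,b\in B$ define $a\boxtimes b\in C$ by
\[
(a\boxtimes b)(\omega)=a(\omega)\otimes\overline{b(\omega)}.
\]
This operation respects products and adjoints. Each $k\in K$ induces an
automorphism $\tilde k$ of $R\vt R$ with
$\tilde k(y\otimes\overline{y'})=k(y)\otimes\overline{k(y')}$, which we let act on $C$
pointwise. Using these in \eqref{eq:act1} gives automorphisms $\tilde\sigma_j$ of $C$
with $\tilde\sigma_j(a\boxtimes b)=\sigma_{g_j}(a)\boxtimes\sigma_{g_j}(b)$. Put
\[
W_j=w_j\boxtimes w_j,\qquad W_j'=w_j'\boxtimes w_j',\qquad
\tilde\beta_j=\Ad W_j\circ\tilde\sigma_j .
\]
The elements $a\boxtimes b$ with $a,b\in A$ generate an abelian von Neumann algebra
$\cl A$, which is invariant under $\tilde\beta_j$. Since
$\tau(a\boxtimes b)=\tau(\E_Z(a)\E_Z(b)^*)$ and $Z\subseteq A$, we have
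\begin{equation}\label{eq:EA}
\E_{\cl A}(a\boxtimes b)=\E_A(a)\boxtimes\E_A(b),\qquad a,b\in B.
\end{equation}

We next construct almost invariant vectors in $\cl A$. Let $N$ run through an
increasing sequence of finite sets with union $I$, and write $o(1)$ for a quantity
tending to 0 along this sequence. Let $\E_N$ be the expectation of $B$ onto
$Z\otimes R_N$. Identify $R_N$ with a full matrix algebra, let
$p_N\in R_N\otimes R_N$ be the rank one projection onto the span of
$\sum_se_s\otimes e_s$, where $(e_s)$ is the standard basis, and put $d_N=4^{|N|}p_N$.
Then
\begin{equation}\label{eq:dN}
\tau(d_N(a\boxtimes b))=\tau(\E_N(a)\E_N(b)^*),\qquad a,b\in B.
\end{equation}
The element $d_N$ is fixed by every $\tilde k$, and hence by $\tilde\sigma_j$. By
\eqref{eq:dN},
\[
\|W_jd_N^{1/2}-d_N^{1/2}\|_2^2=2-2\|\E_N(w_j)\|_2^2=o(1),
\]
and so $\|\tilde\beta_j(d_N)-d_N\|_1=o(1)$. Define $\eta_N=\E_{\cl A}(d_N)^{1/2}$, a
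positive element of $\cl A$ with $\|\eta_N\|_2=1$. The expectation $\E_{\cl A}$ commutes
with $\tilde\beta_j$ and is contractive for $\|\cdot\|_1$. The inequality
$|s-t|^2\le|s^2-t^2|$ for $s,t\ge0$, applied in $\cl A$, therefore gives
\begin{equation}\label{eq:ai}
\|\tilde\beta_j(\eta_N)-\eta_N\|_2=o(1).
\end{equation}
By \eqref{eq:EA} and \eqref{eq:dN},
\begin{equation}\label{eq:eta}
\tau(\eta_N^2(a\boxtimes b))=\tau\big(\E_N\E_A(a)\,(\E_N\E_A(b))^*\big),\qquad a,b\in B.
\end{equation}

In particular, $\|(a\boxtimes1)\eta_N\|_2=\|(1\boxtimes a)\eta_N\|_2=\|a\|_2$ for $a\in B$.
Changing one leg at a time, we find $\|(W_j-W_j')^*\eta_N\|_2\le2\delta$, and so
\[
\|W_j^*\eta_NW_j-W_j'^*\eta_NW_j'\|_2\le4\delta .
\]
Together with \eqref{eq:ai}, this yields
\begin{equation}\label{eq:pert}
\|W_j'\tilde\sigma_j(\eta_N)W_j'^*-\eta_N\|_2\le4\delta+o(1).
\end{equation}
Since $\Omega=\Omega_F\times\Omega_J$, we may write
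\[
L^2(C)=L^2\big(\Omega_F;L^2(R_F\otimes R_F)\big)\otimes L^2\big(\Omega_J;L^2(R_J\vt R_J)\big).
\]
The automorphism $\tilde\sigma_j$ is a tensor product for this decomposition, and
$\Ad W_j'$ acts only on the first factor. Thus $\Ad W_j'\circ\tilde\sigma_j$ has the
form $V_j\otimes U_j$ of Lemma \ref{lem:gap}, with $\pi(k)=\tilde k$. That lemma and
\eqref{eq:pert} give $\|\eta_N-(1\otimes P)\eta_N\|_2\le8\delta+o(1)$. Since $K_J$ fixes
the range of $1\otimes P$,
\begin{equation}\label{eq:Kinv}
\|\tilde k(\eta_N)-\eta_N\|_2\le16\delta+o(1),\qquad k\in K_J.
\end{equation}

Finally, for any unitary $b\in B$, equation \eqref{eq:eta} shows that
\begin{equation}\label{eq:dist}
\lim_N\|(b\boxtimes b)\eta_N-\eta_N\|_2^2=2-2\|\E_A(b)\|_2^2=2\|b-\E_A(b)\|_2^2 .
\end{equation}
If $a\in A$ is unitary, then $\|(a\boxtimes a)\eta_N-\eta_N\|_2=o(1)$. Apply $\tilde k$ to
this and use \eqref{eq:Kinv} twice. With $b=k(a)$, we get
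$\|(b\boxtimes b)\eta_N-\eta_N\|_2\le32\delta+o(1)$. By \eqref{eq:dist},
$\|b-\E_A(b)\|_2\le32\delta/\sqrt2<\vp$.
\end{proof}

For $y\in B$ let
\[
\lambda(y)=\|\E_A(y)\|_2^2 .
\]
When $y$ is unitary, $1-\lambda(y)$ is the square of the distance from $y$ to $A$.
The next lemma shows that a quarter turn forces its axis into $A$.

\begin{lem}\label{lem:force}
As $i\to\infty$ in $S_z$, we have $\lambda(z_i)\to1$ and $\lambda(x_i)\to0$. As
$i\to\infty$ in $S_x$, we have $\lambda(x_i)\to1$ and $\lambda(z_i)\to0$.
\end{lem}

\begin{proof}
By symmetry we need only treat $S_z$. Given $\vp>0$, take $F$ from
Lemma \ref{lem:near} and let $i\in S_z\backslash F$. Let $r\in K_i$ be the quarter turn
$r_z$ in position $i$. For a self-adjoint unitary $a\in A$, put
$a_\pm=(a\pm z_iaz_i)/2$. These are self-adjoint contractions, $a_+$ commutes with
$z_i$, and $a_-$ anticommutes with $z_i$. With $c=\sqrt{-1}\,z_ia_-$, we have
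\[
r(a)=a_+-c,\qquad r^2(a)=a_+-a_-,\qquad r^{-1}(a)=a_++c .
\]
Each of these is within $\vp$ of $A$ in $\|\cdot\|_2$. Hence
\[
\|a_--\E_A(a_-)\|_2\le\vp/2,\qquad\|c-\E_A(c)\|_2\le\vp .
\]
Since $A$ is abelian, it follows that $\|ca_--a_-c\|_2\le3\vp$. On the other hand,
$ca_--a_-c=2\sqrt{-1}\,z_ia_-^2$. Therefore $\|a_-\|_2^2\le\|a_-^2\|_2\le3\vp/2$, and
\[
\|az_ia-z_i\|_2=2\|a_-\|_2\le\sqrt{6\vp}.
\]
The self-adjoint unitaries of the masa $A$ form a group which generates it, so
$\E_A(z_i)$ lies in the closed convex hull of the elements $az_ia$. Thus
$\|z_i-\E_A(z_i)\|_2\le\sqrt{6\vp}$, which proves that $\lambda(z_i)\to1$.

Let $\vp_i=\|z_i-\E_A(z_i)\|_2$. Both $\E_A(z_ix_i)$ and $\E_A(x_iz_i)=-\E_A(z_ix_i)$ are
within $\vp_i$ of $\E_A(z_i)\E_A(x_i)$, so this product has $\|\cdot\|_2$-norm at most
$\vp_i$. Then $\|\E_A(x_i)\|_2=\|z_i\E_A(x_i)\|_2\le2\vp_i\to0$.
\end{proof}

A bounded sequence $(y_m)$ is {\em central} in $B$ if $\|y_mb-by_m\|_2\to0$ for all
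$b\in B$. This holds when $y_m\in R_{J_m}$ and each $i\in I$ lies in only finitely
many of the sets $J_m$.

\begin{lem}\label{lem:dich}
Let $(y_m)$ be a sequence of self-adjoint unitaries in $R$ which is central in $B$.
\begin{itemize}
\item[(i)] If $k(y_m)=\pm y_m$ for all $k\in K$ and all $m$, then
$\lambda(y_m)(1-\lambda(y_m))\to0$.
\item[(ii)] For each $n\in\Lambda$, $\lambda(\theta_n(y_m))-\lambda(y_m)\to0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) If $v\in B$ is a unitary normalizing $A$, then
\[
\|v\E_A(y_m)v^*-\E_A(y_m)\|_2\le\|vy_mv^*-y_m\|_2\to0 .
\]
By Proposition \ref{prop:inv}, $A$ is Cartan in $B$, so $(\E_A(y_m))$ is central in $B$.

Let $g$ be $g_1$ or $g_2$. The hypothesis and \eqref{eq:act1} give
$\sigma_g(y_m)=f_my_m$, where $f_m\in Z\subseteq A$ takes the values $\pm1$. Since $\beta_g$
commutes with $\E_A$,
\[
\sigma_g(\E_A(y_m))=w_g^*\,\E_A(w_gf_my_mw_g^*)\,w_g .
\]
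Both $(y_m)$ and $(\E_A(y_m))$ are central, so the $\|\cdot\|_2$-distance from the right
hand side to $f_m\E_A(y_m)$ tends to 0. The signs cancel in $c_m=y_m\E_A(y_m)$, and
we obtain $\|\sigma_g(c_m)-c_m\|_2\to0$. Now apply Lemma \ref{lem:gap} with $J=I$,
$\cl H=L^2(R)$, $\cl K=\bb C$ and $V_j=1$. The range of $P$ is $\bb C1$, so
$\|c_m-\tau(c_m)\|_2\to0$. As $\tau(c_m)=\|c_m\|_2^2=\lambda(y_m)$, this says that
$\lambda(y_m)-\lambda(y_m)^2\to0$.

(ii) With $h=h_n$, we have
$\lambda(y_m)=\lambda(\beta_h(y_m))=\lambda(w_h\theta_n(y_m)w_h^*)$, and the sequence
$(\theta_n(y_m))$ is central in $B$.
\end{proof}

We can now decide when $M$ has a Cartan masa.

\begin{thm}\label{thm:exist}
The factor $M$ has a Cartan masa if and only if $I$ has an admissible subset.
\end{thm}

\begin{proof}
One direction is Proposition \ref{prop:pos}. For the other, Lemma \ref{lem:into}
provides a Cartan masa $A\subseteq B$. Put
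\[
L=\{i\in I\colon\ \lambda(z_i)>1/2\}.
\]
By Lemma \ref{lem:force}, the sets $S_z\backslash L$ and $S_x\cap L$ are finite. Moreover
$\lambda(z_i)(1-\lambda(z_i))\to0$ as $i\to\infty$. This follows from
Lemma \ref{lem:force} for $i\in S_x$, and from \eqref{eq:axes} and
Lemma \ref{lem:dich}(i) for $i\notin S_x$. By Lemma \ref{lem:dich}(ii),
$\lambda(z_{\theta_n(i)})-\lambda(z_i)\to0$ for each $n$. So, with finitely many
exceptions, $i\in L$ if and only if $\theta_n(i)\in L$. Thus $L$ is admissible.
\end{proof}

When $S_z$ is empty, the empty set is admissible, and $M$ has the Cartan masa
$A_\emptyset$ generated by $Z$ and the $x_i$.

\begin{thm}\label{thm:unique}
Suppose that $S_z=\emptyset$. Then $M$ has a unique Cartan masa if and only if every
admissible set is finite.
\end{thm}

\begin{proof}
Suppose that every admissible set is finite, and let $A\subseteq B$ be a Cartan masa
of $M$. For finite $J\subseteq I$ put $x_J=\prod_{i\in J}x_i$. By \eqref{eq:axes},
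$k(x_J)=\pm x_J$ for all $k\in K$. As in the previous proof,
Lemmas \ref{lem:force} and \ref{lem:dich} show that
$L=\{i\colon\ \lambda(x_i)\le1/2\}$ is admissible. It is therefore finite.

Write $d(y)=\|y-\E_A(y)\|_2$. There is a finite set $F\supseteq L$ such that
\begin{equation}\label{eq:gapJ}
d(x_J)\le1/10\quad\text{or}\quad d(x_J)\ge9/10
\end{equation}
for every finite $J\subseteq I\backslash F$. Otherwise there would be a sequence of
disjoint sets $J$ violating \eqref{eq:gapJ}, contrary to Lemma \ref{lem:dich}(i). For
$i\notin F$ we have $d(x_i)^2<1/2$, so $d(x_i)\le1/10$. Since
$d(x_Jx_i)\le d(x_J)+d(x_i)$, induction on $|J|$ and \eqref{eq:gapJ} give
$d(x_J)\le1/10$ for all finite $J\subseteq I\backslash F$.

The unitaries $fx_J$, with $f\in Z$ unitary and $J\subseteq I$ finite, form a group
generating $A_\emptyset$. Each of them satisfies
\[
\sum_{J_0\subseteq F}\|\E_A(x_{J_0}fx_J)\|_2^2\ge\lambda(x_{J\backslash F})\ge99/100 .
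\]
By (R1), $A_\emptyset\prec A$, and by (R2) the two masas are unitarily conjugate. In
view of Lemma \ref{lem:into}, this proves uniqueness.

Conversely, let $L$ be an infinite admissible set, so that $A_L$ is Cartan in $M$. We
claim that
\begin{equation}\label{eq:nonconj}
\lim_{i\to\infty}\|\E_{A_\emptyset}(yz_iy')\|_2=0,\qquad y,y'\in M.
\end{equation}
By linearity and approximation we may take $y=bu_g$ and $y'=u_{g'}b'$, where
$b,b'\in Z\otimes R_F$ for a finite set $F$. The expectation vanishes unless
$g'=g^{-1}$, in which case $yz_iy'=b\sigma_g(z_i)b'$. By \eqref{eq:axes},
\eqref{eq:act1} and \eqref{eq:act2}, there is a permutation $\theta$ of $I$, depending
on $g$, such that $\sigma_g(x_i)$ is the product of $x_{\theta(i)}$ and a unitary of $Z$.
If $\theta(i)\notin F$, then $b\sigma_g(z_i)b'$ anticommutes with the unitary
$x_{\theta(i)}\in A_\emptyset$, and so has expectation 0. This proves
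\eqref{eq:nonconj}. Since $z_i\in A_L$ for infinitely many $i$, no unitary conjugates
$A_L$ onto $A_\emptyset$.
\end{proof}

\section{Inductive limits of factors}\label{sec5}

The simplest choice of data in Section \ref{sec3} already answers Popa's question
about inductive limits.

\begin{thm}\label{thm:limit}
There is a type \IIone\ factor $M$ without Cartan masas which is generated by an
increasing sequence of subfactors $M_0\subseteq M_1\subseteq\cdots$ with the following
properties:
\begin{itemize}
\item[(i)] $M_n\cong\bb M_{2^n}\otimes(L^\infty(\Omega)\rtimes\bb F_2)$ for a fixed free
ergodic probability measure preserving action of $\bb F_2$ on $\Omega$. In particular,
each $M_n$ is a group measure space factor with a unique Cartan masa.
\item[(ii)] $[M_{n+1}:M_n]=4$.
\end{itemize}
\end{thm}

\begin{proof}
Take $I=S_x=S_z=\Nats$ and $\Lambda=\emptyset$, so that $\Gamma=\bb F_2$. An admissible
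set would be both finite and cofinite. By Theorem \ref{thm:exist}, $M$ has no Cartan
masa.

For $F=\{1,\ldots,n\}$, the algebra $Z\otimes R_F$ is invariant under $\sigma$. Put
$M_n=(Z\otimes R_F)\rtimes\Gamma$. These algebras increase and generate $M$. Choose
unitaries $v_j\in Z\otimes R_F$ such that $\Ad v_j(\omega)$ is the $K_F$-component of
$\omega(g_j)$. The unitaries $v_j^*u_{g_j}$ commute with $R_F$ and implement the action
of $g_j$ on $Z$. The word in them which corresponds to $g\in\Gamma$ lies in
$(Z\otimes R_F)u_g$, so it has expectation 0 onto $Z$ when $g\ne e$. Together with $Z$
they therefore generate a copy of $Z\rtimes\bb F_2$. This copy and $R_F$ generate
$M_n$, giving the isomorphism in (i). Thus $M_n$ is the factor of a free ergodic
action of $(\bb Z/2^n\bb Z)\times\bb F_2$. Its Cartan masa is unique by \cite{PV}, or by
Lemma \ref{lem:into} and the fact that all masas of $Z\otimes R_F$ are unitarily
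conjugate, \cite{Ka}.

The four unitaries $1,x_{n+1},z_{n+1},x_{n+1}z_{n+1}$ form an orthonormal basis for
$M_{n+1}$ as a right $M_n$-module, which proves (ii).
\end{proof}

\begin{rem}
By \cite{Pmasa}, the factor $M$ of Theorem \ref{thm:limit} has a masa with
Puk\'anszky invariant $\{1\}$. This gives a new proof of the existence of s-thin
factors without Cartan masas, first established in \cite{KV}.$\hfill\square$
\end{rem}

\section{Computations of complexity}\label{sec6}

The von Neumann algebras on a fixed separable Hilbert space form a standard Borel
space under the Effros Borel structure. Commutants and intersections are Borel
operations, as is passing from a bounded sequence to the algebra that it
generates, and the type \IIone\ factors form a Borel subset $\cl F$,
\cite{Ef,Ni}. One can choose a sequence which is dense in the unit ball of
$M\in\cl F$ as a Borel function of $M$, and the moments of this sequence are then
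Borel functions as well. Consequently any condition formed from inequalities
between such moments, by countable conjunctions, countable disjunctions and
negations, defines a Borel subset of $\cl F$. Local approximation properties such as
hyperfiniteness, property $\Gamma$ and s-thinness are all of this kind.

Let $\Sigma$ be the set of finite sequences in $\Nats=\{1,2,\ldots\}$, and write $sn$
for the sequence $s$ followed by $n$. A {\em tree} is a nonempty subset
$T\subseteq\Sigma$ closed under taking initial segments. A {\em branch} of $T$ is an
element of $\Nats^\Nats$ all of whose finite initial segments lie in $T$. The trees
form a closed subset of $2^\Sigma$, and those having a branch form a {\em complete
analytic} set, \cite[Theorem 27.1]{Kec}. This means that the set is analytic, and
that every analytic subset of a standard Borel space is its preimage under some
Borel map. Such a set is neither Borel nor coanalytic.

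We attach a family of permutations to each tree $T$. The construction follows a
depth first traversal of $\Sigma$, as in the Kleene--Brouwer ordering. For
$s\in\Sigma$ introduce two symbols $s^-$ and $s^+$, standing for entering and leaving
$s$. Let $V$ be the set of all these symbols and let $I=V\times\Nats$. We call
$\{v\}\times\Nats$ the {\em row} of $v$. To {\em exchange the rows} of $v$ and $v'$ is to
exchange $(v,j)$ and $(v',j)$ for all $j$. The family $(\theta_n)_{n\in\Lambda}$ consists
of the following permutations, each of which fixes all points not mentioned.

\begin{itemize}
\item[(P1)] The permutation exchanging $(v,2j-1)$ and $(v,2j)$ for all $v,j$, and the
one exchanging $(v,2j)$ and $(v,2j+1)$ for all $v,j$.
\item[(P2)] For each $s$, the exchange of the rows of $s^-$ and $(s1)^-$. For each $s$
and $m$, the exchange of the rows of $(sm)^+$ and $(s(m+1))^-$.
\item[(P3)] For each $s$, the permutation exchanging $((sm)^+,m)$ and $(s^+,m)$ for all
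$m$.
\item[(P4)] For each $s$, the exchange of the rows of $s^-$ and $s^+$ if $s\notin T$, and
the identity if $s\in T$.
\end{itemize}

The index set $\Lambda$ does not depend on $T$, and only the permutations in (P4) do.

\begin{lem}\label{lem:tree}
\begin{itemize}
\item[(i)] If $T$ has no branch, then every almost invariant subset of $I$ is finite
or cofinite.
\item[(ii)] For each $\alpha\in\Nats^\Nats$ there is a set $L_\alpha\subseteq I$ which
contains the row of $\emptyset^-$, is disjoint from the row of $\emptyset^+$, and
differs by a finite set from its image under each permutation in {\rm (P1)--(P3)}.
It is invariant under the permutation {\rm (P4)} for $s$, unless $s\notin T$ and $s$ is
an initial segment of $\alpha$. In particular, $L_\alpha$ is almost invariant when
$\alpha$ is a branch of $T$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $L$ be almost invariant. By (P1), $1_L(v,j)=1_L(v,j+1)$ for all but finitely
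many pairs $(v,j)$. Hence there is $\chi\colon V\to\{0,1\}$ such that $1_L(v,j)=\chi(v)$
for all but finitely many pairs $(v,j)$. From (P2) and (P3) we obtain, for each $s$,
\begin{align}
\chi(s^-)&=\chi((s1)^-),\qquad\chi((sm)^+)=\chi((s(m+1))^-)\quad\text{for all }m,\label{eq:succ}\\
\chi(s^+)&=\chi((sm)^+)\quad\text{for all sufficiently large }m.\label{eq:lim}
\end{align}
Call $s$ {\em active} if $\chi(s^-)\ne\chi(s^+)$. By (P4), active sequences belong to
$T$. If no $sm$ is active, then \eqref{eq:succ} gives $\chi(s^-)=\chi((sm)^+)$ for all
$m$, and \eqref{eq:lim} shows that $s$ is not active. So every active sequence has an
active one-term extension, and would lead to a branch of $T$. There are thus no
active sequences. Then \eqref{eq:succ} shows that $\chi$ is constant, so $L$ is finite
or cofinite.

(ii) If $s$ is an initial segment of $\alpha$, put $\chi(s^-)=1$ and $\chi(s^+)=0$.
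Otherwise look at the first position where $s$ and $\alpha$ differ. Give both
$\chi(s^-)$ and $\chi(s^+)$ the value 1 if $s$ is smaller there, and the value 0 if it is
larger. If $s$ is not an initial segment of $\alpha$, then all terms in
\eqref{eq:succ} and \eqref{eq:lim} are equal. If it is, and $l$ is the next term of
$\alpha$, then $\chi((sm)^-)=1$ exactly when $m\le l$, and $\chi((sm)^+)=1$ exactly when
$m<l$. So \eqref{eq:succ} and \eqref{eq:lim} hold in this case too, and
$L_\alpha=\{(v,j)\colon\ \chi(v)=1\}$ has the required properties.
\end{proof}

Fix subsets $S_x,S_z\subseteq I$. The objects $\Gamma$, $K$, $\Omega$ and $B$ of
Section \ref{sec3} then do not depend on $T$, and only the action $\sigma$ does. We
represent $B\rtimes_\sigma\Gamma$ on $L^2(B)\otimes\ell^2(\Gamma)$ in the usual way. It is
generated by $B\otimes1$ and, for each $g$ in the basis of $\Gamma$, the tensor product
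of the unitary implementing $\sigma_g$ with left translation by $g$. Each of these
operators depends on at most one coordinate of $T\in2^\Sigma$. It follows that
$T\mapsto B\rtimes_\sigma\Gamma$ is a Borel map into $\cl F$.

Our main theorem is obtained by combining this with Theorem \ref{thm:exist}.

\begin{thm}\label{thm:main}
The set of separable type \IIone\ factors having a Cartan masa is complete analytic,
and in particular is not Borel.

More precisely, there is a Borel map $T\mapsto M_T$ from trees to $\cl F$ such that
$M_T$ has a Cartan masa if and only if $T$ has a branch. Every $M_T$ is an inductive
limit of subfactors with Cartan masas, and has a masa with Puk\'anszky invariant
$\{1\}$.
\end{thm}

\begin{proof}
A factor $M\in\cl F$ has a Cartan masa if and only if there are a self-adjoint
contraction $a$ and a sequence of unitaries $(v_m)$ such that
\[
\{v_m\colon m\in\Nats\}''=M,\qquad\{a\}'\cap M=\{a\}'',\qquad
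\{v_mav_m^*\}''=\{a\}''\quad(m\in\Nats).
\]
These are Borel conditions on $(M,a,(v_m))$, so the set in question is analytic.

Let $S_z$ be the row of $\emptyset^-$, let $S_x$ be the row of $\emptyset^+$, and let $M_T$
be the resulting factor. If $\alpha$ is a branch of $T$, then $L_\alpha$ is admissible.
Since $S_z$ and $S_x$ are infinite, an admissible set is neither finite nor cofinite,
so by Lemma \ref{lem:tree}(i) there is none when $T$ has no branch. By
Theorem \ref{thm:exist}, $M_T$ has a Cartan masa exactly when $T$ has a branch. This
proves completeness.

Now let $T$ be arbitrary, and let $\Gamma'$ be generated by $\Gamma_0$ and finitely many
of the $h_n$. Only finitely many $s\notin T$ occur in the corresponding permutations of
type (P4), and none of them is the empty sequence. If the first term of $\alpha$ is
large enough, then none of them is an initial segment of $\alpha$. By
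Lemma \ref{lem:tree}(ii) and Proposition \ref{prop:pos}, $A_{L_\alpha}$ is a Cartan masa
of the subfactor $B\rtimes\Gamma'$. An increasing sequence of such subfactors generates
$M_T$. The last assertion follows because the factors having a masa with Puk\'anszky
invariant $\{1\}$ are closed under inductive limits, \cite{Pmasa}.
\end{proof}

Thus the existence of a Cartan masa has no Borel criterion even among the s-thin
factors. The same permutations deal with uniqueness.

\begin{thm}\label{thm:main2}
There is a Borel map $T\mapsto N_T$ from trees to $\cl F$ such that every $N_T$ has a
Cartan masa, and this masa is unique if and only if $T$ has no branch. Hence the set
of separable type \IIone\ factors with a unique Cartan masa is not analytic, and in
particular is not Borel.
\end{thm}

\begin{proof}
Let $S_z=\emptyset$, let $S_x$ be the row of $\emptyset^+$, and let $N_T$ be the resulting
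factor. It contains the Cartan masa $A_\emptyset$. An admissible set cannot be
cofinite, so by Lemma \ref{lem:tree}(i) all admissible sets are finite when $T$ has no
branch. If $\alpha$ is a branch, then $L_\alpha$ is an infinite admissible set. The
first assertion now follows from Theorem \ref{thm:unique}. The second follows because
the set of trees without a branch is not analytic.
\end{proof}

\begin{rem}
The random rotations can introduce a 2-cocycle on the equivalence relation of $A_L$,
and we do not claim that $M_T$ is a group measure space factor when $T$ has a branch.
So Theorem \ref{thm:main} does not determine the complexity of the class of group
measure space factors, although Theorem \ref{thm:limit} shows that this class is not
closed under inductive limits. Nor does it determine the complexity of the set of
countable groups $G$ for which $L(G)$ has a Cartan masa.$\hfill\square$
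\end{rem}

\end{document}
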